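\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\mf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[$L^\infty$ norms of CM forms]{A sub-Weyl bound for the $L^\infty$ norms of holomorphic CM forms on compact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalized holomorphic form of weight $k$ with complex multiplication on a compact Shimura curve over a totally real field. We prove that
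\[ \|f\|_\infty \ll k^{\frac16-\frac1{366}+\eps} \]
for every $\eps>0$. The exponent $1/4$, known for all newforms over $\mf Q$, corresponds to the convexity bound for the associated $L$-functions, and $1/6$ to the Weyl bound. The theorem is deduced from a bound for the Taylor coefficients of a theta function along an arbitrary complex line.
\end{abstract}
\maketitle

\section{Introduction}
The sup-norm problem asks how large an $L^2$-normalized Hecke eigenform can be at a single point. For a holomorphic form $f$ of weight $k$ on a quotient $\Gamma\backslash\mf H$ of the upper half-plane, the quantity to be estimated is
\[ \|f\|_\infty=\sup_{z=x+iy\in\mf H}\ y^{k/2}|f(z)|. \]
For $\Gamma=SL(2,\mf Z)$, Xia \cite{xia} showed that $\|f\|_\infty=k^{1/4+o(1)}$. The large values he finds lie high in the cusp, so one expects much smaller norms on a compact quotient.

Iwaniec and Sarnak \cite{is} obtained the first power saving on compact arithmetic surfaces, for Maass forms. Das and Sengupta \cite{ds} carried their method over to the weight aspect. They lowered the trivial exponent $1/2$ to $1/2-2/131$, and suggested that the truth might be $\|f\|_\infty\ll k^\eps$. Khayutin and Steiner \cite{ks} then proved
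\begin{equation}\label{ksbound}
\|f\|_\infty\ll k^{\frac14+\eps}
\end{equation}
for newforms on Eichler orders over $\mf Q$, by means of a sharp fourth moment estimate. See \cite{kns} for a version uniform in the level.

These exponents can be measured against $L$-functions. At a CM point, Waldspurger's formula expresses $y^k|f(z)|^2$ through central values of conductor about $k^2$. Thus \eqref{ksbound} has the strength of the convexity bound for these values, the exponent $1/6$ has the strength of the Weyl bound, and $k^\eps$ has that of the Lindel\"of hypothesis.

In this paper we pass the Weyl exponent, at every point of the surface, for forms with complex multiplication. Let $\Gamma$ be a congruence group in a quaternion division algebra over a totally real field, split at exactly one real place. Let $k$ be a positive even integer, and let $C_k(\Gamma)$ be the space of CM forms of weight $k$ for $\Gamma$ (see section~\ref{cm}).

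\begin{thm}\label{mainthm}
Let $f\in C_k(\Gamma)$ have Petersson norm one. Then for all $\eps>0$,
\[ \|f\|_\infty\ll k^{\frac{10}{61}+\eps}=k^{\frac16-\frac1{366}+\eps}. \]
The implied constant depends only on $\eps$ and $\Gamma$.
\end{thm}

This falls short of the question of Das and Sengupta in two ways: the exponent is still positive, and the proof says nothing about forms without complex multiplication. CM forms are also a thin family, and they require level structure. There are none for the maximal orders over $\mf Q$ considered in \cite{ds}, but they occur in infinitely many weights on every sufficiently deep congruence cover.

The closest earlier results concern special families in the eigenvalue aspect, on non-compact surfaces. Huang \cite{hu} proved the bound $\lambda^{3/16+\eps}$ for dihedral Maass forms by amplification. Blomer \cite{bl} reached the Weyl exponent $\lambda^{1/6+\eps}$ for Eisenstein series on compact sets, by viewing them as Epstein zeta functions.

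We use neither amplification nor a fourth moment. CM forms are theta lifts from $U(1)$ (see \cite{sh,ch}). As a consequence, $f(z)$ is essentially the $(k-1)$-th Taylor coefficient of a theta function on an abelian variety, taken along a line which depends on $z$ and is in general irrational. \thmref{mainthm} therefore follows from a statement in which no arithmetic is left.

Let $\Lambda$ be a lattice in $\mf C^D$. By a \emph{theta function} for $\Lambda$ we mean an entire function $\vartheta$ such that $|\vartheta(w)|e^{-\pi|w|^2/2}$ is $\Lambda$-periodic. We denote the maximum of this periodic function by $\|\vartheta\|$, and write
\begin{equation}\label{taylor}
\vartheta(t,0,\dots,0)=\sum_{n\ge0}a_n\,e_n(t),\qquad e_n(t)=\Big(\frac{\pi^n}{n!}\Big)^{1/2}t^n .
\end{equation}

\begin{thm}\label{thetathm}
For all $n\ge1$ and $\eps>0$,
\[ \sum_{|m-n|\le n^{20/61}}|a_m|^2\ll n^{\frac{20}{61}+\eps}\|\vartheta\|^2, \]
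uniformly for $\Lambda$ in a compact set of lattices. In particular $a_n\ll n^{10/61+\eps}\|\vartheta\|$.
\end{thm}

Since we may rotate $\Lambda$, the bound is uniform over all complex lines through the origin. To prove it, we express the generating function of $|a_m|^2$ as a sum over a lattice in $\mf C^D$, in which only points near the line matter. This turns the short sum into an analogue of the circle problem for a planar cut-and-project set. Such a set is not a group, but it has enough translations for van der Corput's method to apply.

The generating function is a form of Janssen's representation in time-frequency analysis \cite{ja}. For $D=1$ it is closely related to the factorization formula of Rodriguez Villegas and Zagier \cite{rz}. Bounding one coefficient by a short mean square is also the strategy of Reznikov \cite{re} for spherical Fourier coefficients of a fixed Maass form. The differencing argument follows the classical one for $\mf Z^2$, for which see \cite{gk}.

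\section{Notation and setup}
We write $e(x)=e^{2\pi ix}$. A quantity is \emph{negligible} if it is $O(n^{-B})$ for every $B$.

\subsection{Quaternion algebras and congruence groups}
Let $F$ be a totally real field of degree $d$, with adele ring $\mf A$. Let $A$ be a quaternion division algebra over $F$ which is split at one real place $v_1$ and ramified at the others. We denote its involution, reduced norm and reduced trace by $x\mapsto\bar x$, $N$ and $\operatorname{tr}$. Put $G=A^\times$, and let $G^1$ be the kernel of $N$. For a compact open subgroup $U\subset G(\mf A_{\rm fin})$, let
\[ \Gamma=\{\gamma\in G(F)\cap U : N(\gamma)\text{ is totally positive}\}. \]
This group acts on $\mf H$ through $v_1$, with compact quotient. If $F=\mf Q$ and $U=\widehat R^\times$ for an order $R$, it is the group $R(1)$ of units of norm one. We regard $U$ as part of the datum $\Gamma$. The space $M_k(\Gamma)$ consists of the holomorphic $f$ with $f|_k\gamma=f$ for all $\gamma\in\Gamma$, where the slash operator is normalized so that scalars act trivially.

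\subsection{CM forms}\label{cm}
Let $G_\infty^+$ be the identity component of $G(F\otimes\mf R)$, and let $Z_\infty^+$ be that of its centre. For $f\in M_k(\Gamma)$ define a function on the compact space $Z^+_\infty G(F)\backslash G(\mf A)$ by
\[ \phi_f(\gamma gu)=(f|_k\,g_{v_1})(i)\qquad(\gamma\in G(F),\ g\in G_\infty^+,\ u\in U), \]
and by zero elsewhere. Then $\|\phi_f\|_\infty=\|f\|_\infty$, and $\|\phi_f\|_2$ is a fixed multiple of the Petersson norm of $f$. We have an orthogonal decomposition
\begin{equation}\label{decomp}
\phi_f=\sum_\pi\phi_\pi
\end{equation}
over automorphic representations $\pi$ such that $\pi^U\ne0$, $\pi_{v_1}$ is the discrete series of weight $k$, and $\pi_v$ is trivial at the other real places.

We say that $\pi$ is \emph{CM} if its Jacquet--Langlands transfer is automorphically induced from a unitary Hecke character $\chi$ of a quadratic extension $K/F$. The space $C_k(\Gamma)$ consists of those $f$ for which only CM representations occur in \eqref{decomp}.

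Let $\pi$ be such a representation. Its transfer is square-integrable at the real places and at the places where $A$ ramifies. So $K$ is totally imaginary and embeds in $A$. The conductor of the transfer is bounded in terms of $U$, which bounds both the discriminant of $K$ and the finite conductor of $\chi$. Moreover $k$ determines $\chi$ at each infinite place up to complex conjugation. Hence $K$ lies in a finite set independent of $k$, and
\begin{equation}\label{few}
\#\{\text{CM representations $\pi$ occurring in \eqref{decomp}}\}\ll_\Gamma1 .
\end{equation}

\subsection{Theta lifts}\label{lifts}
Fix $K\subset A$ and $\delta\in K^\times$ with $\bar\delta=-\delta$. Let $W$ be the space $A$ with the symplectic form $\operatorname{tr}(\delta\bar xy)$. The group
\[ \mc G=\{(g,h)\in G\times K^\times : N(g)=N(h)\} \]
acts symplectically on $W$ by $x\mapsto gxh^{-1}$. It contains $G^1\times K^1$, where $K^1$ is the norm one torus. Fix an additive character and a splitting of the metaplectic cover, as in \cite{ch}. We obtain a unitary Weil representation $\omega$ of $\mc G(\mf A)$ on the Schwartz space $\mc S(\mf A^2)$, with local factors $\mc S_v$. The functional $\Theta(\varphi)=\sum_{x\in F^2}\varphi(x)$ is invariant under $\mc G(F)$ and under the $F$-points of the Heisenberg group of $W$.

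Let $\chi'$ be a unitary Hecke character of $K$, and let $G(\mf A)^+$ be the image of $\mc G(\mf A)$ in $G(\mf A)$. For $(g,h)\in\mc G(\mf A)$ put
\begin{equation}\label{lift}
\theta(\varphi)(g)=\int_{K^1(F)\backslash K^1(\mf A)}\Theta\big(\omega(g,h_1h)\varphi\big)\,\chi'(h_1h)\,dh_1 .
\end{equation}
Extend $\theta(\varphi)$ to $G(F)G(\mf A)^+$ by left invariance, and then to $G(\mf A)$ by zero. Define local Hermitian forms by
\[ Z_v(\varphi_v,\varphi'_v)=\int_{K^1_v}\langle\omega(1,h)\varphi_v,\varphi_v'\rangle\,\chi'_v(h)\,dh, \]
where the maximal compact subgroup of $K_v^1$ has volume one. We shall use the identification of the theta lift and the Rallis inner product formula.

\begin{thm}[see {\cite[\S\S4--5]{ch}}]\label{cited}
Let $\pi$ be a CM representation attached to $(K,\chi)$. There is a character $\chi'$, which differs from $\chi^{\pm1}$ by a character depending only on the splitting, with the following properties.
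\begin{enumerate}
\item[(a)] The functions $\theta(\varphi)$ lie in $\pi$, and are not all zero.
\item[(b)] Let $S$ be a finite set of finite places outside which all the data are unramified. If $\varphi,\varphi'$ are pure tensors whose components at the finite places outside $S$ are the standard vectors, then
\[ \langle\theta(\varphi),\theta(\varphi')\rangle=c\,L^S(1,\tilde\chi)\prod_{v\in S\text{ or }v\mid\infty}Z_v(\varphi_v,\varphi_v'). \]
Here $\tilde\chi(x)=\chi(x/\bar x)$, the Euler product $L^S$ runs over the finite places outside $S$, and $c>0$ does not depend on $\chi$.
\end{enumerate}
\end{thm}

The character $\tilde\chi$ is not real, and its analytic conductor is $O(k^2)$. The classical zero-free region for Hecke $L$-functions (see \cite[\S5.10]{ik}) therefore gives, for fixed $S$,
\begin{equation}\label{Lone}
L^S(1,\tilde\chi)\gg k^{-\eps}.
\end{equation}

\subsection{The Fock model and the convexity bound}
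Let $\langle w,u\rangle=\sum w_j\bar u_j$ on $\mf C^D$. The Fock space consists of the entire functions which are square-integrable against $e^{-\pi|w|^2}dw$. The products $\prod_je_{n_j}(w_j)$ form an orthonormal basis. The Heisenberg group acts through the operators
\[ (\rho(u)P)(w)=e^{\pi\langle w,u\rangle-\pi|u|^2/2}P(w-u), \]
which make sense for every entire $P$ and satisfy
\begin{equation}\label{weylrel}
\rho(u)\rho(u')=e^{-i\pi\im\langle u,u'\rangle}\rho(u+u').
\end{equation}
In this model of the Weil representation, the unitary group acts by linear substitutions, twisted by a square root of the determinant (see \cite[Ch.~1 and~4]{fo}).

Applying Cauchy's estimate to \eqref{taylor} on the circle $\pi|t|^2=n$ gives $|a_n|^2n^ne^{-n}/n!\le\|\vartheta\|^2$. Hence $a_n\ll n^{1/4}\|\vartheta\|$. This is the counterpart of \eqref{ksbound}, and it makes no use of periodicity.

\section{Estimation of the Taylor coefficients}\label{est}
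In this section we prove \thmref{thetathm}. We assume that $\|\vartheta\|=1$. Implied constants may depend on $D$, on $\eps$ and on the compact set of lattices. Put
\[ \Lambda^\circ=\{\mu\in\mf C^D:\im\langle\lambda,\mu\rangle\in\mf Z\text{ for all }\lambda\in\Lambda\}, \]
and write $\mu=(\mu_1,\mu')\in\mf C\times\mf C^{D-1}$. We begin with the generating function.

\begin{lem}\label{gen}
The lattice $\Lambda^\circ$ contains $2\Lambda$ with bounded index. For $\re z>0$,
\begin{equation}\label{mehler}
\sum_{m\ge0}|a_m|^2e^{-(m+\frac12)z}=\frac1{2\sinh(z/2)}\sum_{\mu\in\Lambda^\circ}b(\mu)\,e^{-\pi|\mu'|^2/2}\exp\Big(-\frac\pi2|\mu_1|^2\coth\frac z2\Big).
\end{equation}
Here $|b(\mu)|\le1$, and on each coset of $2\Lambda$ the function $b$ is a constant multiple of $e(\xi(\mu))$ for some real linear form $\xi$.
\end{lem}

\begin{proof}
For $\lambda\in\Lambda$ the entire functions $\rho(-\lambda)\vartheta$ and $\vartheta$ have the same modulus. So
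\begin{equation}\label{autom}
\rho(-\lambda)\vartheta=\alpha(\lambda)\vartheta,\qquad|\alpha(\lambda)|=1 .
\end{equation}
By \eqref{weylrel} this forces $\Lambda\subset\Lambda^\circ$, and shows that $\alpha$ is a character on $2\Lambda$. The index $[\Lambda^\circ:\Lambda]$ is the square of the covolume of $\Lambda$, hence bounded.

Let $\mf M$ denote the mean value over $w\in\mf C^D/\Lambda$, and expand
\begin{equation}\label{fourier}
|\vartheta(w)|^2e^{-\pi|w|^2}=\sum_{\mu\in\Lambda^\circ}c(\mu)\,e(\im\langle w,\mu\rangle).
\end{equation}
Fix $\mu\in\Lambda^\circ$. For $\eta\in\mf C^D$ consider
\[ J_\eta(w)=\vartheta(w+\eta)\,\overline{\vartheta(w)}\,\exp\big(-\pi\langle w+\eta,w+\mu\rangle+\pi\langle\mu,w\rangle\big). \]
By \eqref{autom} this is $\Lambda$-periodic in $w$. It is holomorphic in $\eta$, and $\partial J_\eta/\partial\eta_j=\partial J_\eta/\partial w_j$ has mean zero. Hence $\mf M(J_\eta)$ does not depend on $\eta$. Comparing $\eta=0$ with $\eta=\mu$, we find
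\[ c(\mu)=e^{-\pi|\mu|^2/2}\,b(\mu),\qquad b(\mu):=\mf M\Big((\rho(-\mu)\vartheta)(w)\,\overline{\vartheta(w)}\,e^{-\pi|w|^2}\Big). \]
The function being averaged has modulus at most $1$, so $|b(\mu)|\le1$. By \eqref{weylrel} and \eqref{autom},
\[ b(\mu+\lambda)=e^{i\pi\im\langle\mu,\lambda\rangle}\alpha(\lambda)\,b(\mu)\qquad(\lambda\in\Lambda). \]
For fixed $\mu$ the factor on the right is a character of $\lambda\in2\Lambda$. This proves the assertions about $b$.

Now put $w=(t,0,\dots,0)$ in \eqref{fourier}, and integrate over $t\in\mf C$ against $e^{-\pi s|t|^2}$ with $s>0$. This gives
\[ \sum_{m\ge0}|a_m|^2(1+s)^{-m-1}=\frac1s\sum_{\mu\in\Lambda^\circ}c(\mu)\,e^{-\pi|\mu_1|^2/s}. \]
With $1+s=e^z$ we have $\frac12+\frac1s=\frac12\coth\frac z2$, and \eqref{mehler} follows for real $z>0$. Both sides are holomorphic for $\re z>0$, since $\re\coth(z/2)>0$ there.
\end{proof}

Next we localize to a short range of $m$. Let $n$ be large, let $\eps$ be small, and put
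\[ \nu=n+\tfrac12,\qquad\Delta=n^{20/61},\qquad L_0=n^{1/2+\eps}/\Delta=n^{21/122+\eps}. \]
Fix $\kappa\in C_c^\infty(-1,1)$ such that $\hat\kappa(x)=\int\kappa(t)e^{-itx}dt$ is non-negative on $\mf R$ and at least $1$ on $[-1,1]$. We take $z=1/\nu+it$ in \eqref{mehler} and integrate against $\Delta\,\kappa(\Delta t)e^{i\nu t}\,dt$. The left side becomes $\sum_m|a_m|^2\hat\kappa\big((m-n)/\Delta\big)e^{-(m+1/2)/\nu}$. By positivity,
\begin{equation}\label{window}
\sum_{|m-n|\le\Delta}|a_m|^2\ll\Big|\sum_{\mu\in\Lambda^\circ}b(\mu)\,e^{-\pi|\mu'|^2/2}\,I(|\mu_1|)\Big|,
\end{equation}
where
\[ I(r)=\Delta\int_{\mf R}\frac{\kappa(\Delta t)}{2\sinh(z/2)}\exp\Big(i\nu t-\frac\pi2r^2\coth\frac z2\Big)\,dt . \]

\begin{lem}\label{kernel}
There is a constant $c>0$ such that for all $r\ge0$,
\begin{equation}\label{crude}
I(r)\ll\Delta\,(\log n)\exp(-c\,r^2\Delta^2/n).
\end{equation}
For $1\le r\le4L_0$ we have
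\begin{equation}\label{stat}
I(r)=\frac{\Delta}{(r\sqrt\nu)^{1/2}}\sum_\pm V_\pm(r)\exp\Big(\pm i\,r\sqrt\nu\;\psi\big(r/\sqrt\nu\big)\Big)+O(n^{-10}),
\end{equation}
where $r^jV_\pm^{(j)}(r)\ll_j1$, and $\psi$ is a fixed smooth real function near $0$ with $\psi(0)=2\sqrt\pi$.
\end{lem}

\begin{proof}
On the support of the integrand we have $|z|\le2/\Delta$, $|\sinh(z/2)|\asymp|z|$ and
\begin{equation}\label{recoth}
\re\coth\frac z2=\frac{\sinh(1/\nu)}{\cosh(1/\nu)-\cos t}\gg\frac1{\nu|z|^2}.
\end{equation}
This gives \eqref{crude}.

Let $1\le r\le4L_0$. Put $\beta=r/\sqrt\nu$, $X=r\sqrt\nu$ and $t=\beta\tau$. Then $\beta=o(1)$ and $X\ge\sqrt n$. By \eqref{recoth} the range $|\tau|\le2n^{-\eps}$ is negligible, so we may insert a smooth cutoff to $|\tau|\ge n^{-\eps}$. There $|z|\asymp|t|$. The exponent in $I(r)$ equals $iX\Phi(\tau,\beta)+E$, where
\[ \Phi(\tau,\beta)=\tau+\frac{\pi\beta}2\cot\frac{\beta\tau}2,\qquad E=\frac{\pi r^2}4\int_0^{1/\nu}\frac{ds}{\sinh^2((s+it)/2)} . \]
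We have $(\tau\partial_\tau)^i(r\partial_r)^jE\ll_{i,j}\tau^{-2}$, and $-\re E\gg\tau^{-2}$ by \eqref{recoth}. Thus, up to a negligible error,
\[ I(r)=\Delta\int B(\tau,r)\,e^{iX\Phi(\tau,\beta)}\,\frac{d\tau}\tau,\qquad(\tau\partial_\tau)^i(r\partial_r)^jB\ll_{i,j}1, \]
with $B$ supported where $|\tau|\ge n^{-\eps}$ and $|\beta\tau|\le1/\Delta$.

On this set $\Phi=\tau+\pi\tau^{-1}(1+O(\Delta^{-2}))$, and this formula may be differentiated. Outside the range $1\le|\tau|\le3$ we have $|\tau\partial_\tau\Phi|\gg|\tau|+|\tau|^{-1}$, so integration by parts shows that the contribution is negligible. Inside it, $\Phi$ is smooth in $(\tau,\beta)$ and odd in $\tau$. It has exactly two critical points $\pm\tau(\beta)$, both non-degenerate, and $\tau(0)=\sqrt\pi$. Finitely many terms of the stationary phase expansion with parameters \cite[Thm.~7.7.5 and~7.7.6]{ho} now give \eqref{stat}, with $\psi(\beta)=\Phi(\tau(\beta),\beta)$.
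\end{proof}

The weight $e^{-\pi|\mu'|^2/2}$ confines the sum in \eqref{window} to a slab around a real plane. The following lemma finds cancellation in such sums.

\begin{lem}\label{vdc}
Let $\mc L$ be a lattice in $\mf R^2\times\mf R^l$, lying in a fixed compact set of lattices. Let $\mc L'$ be any translate of $\mc L$, and let $\xi$ be any real linear form. Let $V$ be a smooth function supported in $\{\frac12\le|x|\le2\}\times\{|y|\le1\}$. Let $\Psi$ be a smooth real function on $\{\frac14\le|x|\le4\}$ which is sufficiently close to $|x|$ in the $C^5$ norm. If $L\ge1$ and $\lambda\ge L^{-8/7}$, then
\[ \Sigma:=\sum_{(x,y)\in\mc L'}V(x/L,y)\,e\big(\pm\lambda L^5\Psi(x/L)+\xi(x,y)\big)\ll L^{2+\eps}\lambda^{1/23}. \]
The implied constant depends only on $\eps$, the compact set, and bounds for the derivatives of $V$ and $\Psi$.
\end{lem}

\begin{proof}
The sum has $O(L^2)$ non-zero terms. So we may assume that $\lambda<1$ and that $L$ is large. By conjugation we may take the sign to be $+$. Put $H=\lambda^{-1/23}$. The hypothesis on $\lambda$ gives
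\begin{equation}\label{Hsmall}
H^{39/2}\le L .
\end{equation}

We first apply Weyl differencing. Let $a$ be a bounded function on $\mc L'$, supported where $|x|\le2L$ and $|y|\le1$, and let $1\le Y\le L$. For a large enough constant $C$, the set
\[ \mc Y=\{h=(h_x,h_y)\in\mc L:|h_x|\le Y,\ |h_y|\le C\} \]
has $\asymp Y^2$ elements. Write $|\mc Y|\sum_\mu a(\mu)=\sum_\mu\sum_{h\in\mc Y}a(\mu+h)$. Only $O(L^2)$ points $\mu$ contribute, and we apply the Cauchy--Schwarz inequality to the sum over them. There are $O(Y^2)$ pairs $h,h'\in\mc Y$ with $|h_x-h'_x|<1$, and we estimate these trivially. We obtain
\begin{equation}\label{Aprocess}
\Big|\frac1{L^2}\sum_\mu a(\mu)\Big|^2\ll\frac1{Y^2}+\max_{\substack{h\in\mc L,\ |h_y|\le2C\\1\le|h_x|\le2Y}}\Big|\frac1{L^2}\sum_\mu a(\mu+h)\overline{a(\mu)}\Big| .
\end{equation}
Use \eqref{Aprocess} three times, with $Y=H$, $H^2$ and $H^4$. It then suffices to prove that
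\begin{equation}\label{goal}
\Sigma'\ll L^{2+\eps}H^{-8}
\end{equation}
for each of the resulting triply differenced sums $\Sigma'$.

Write the $x$-components of the three shifts as $r_iu_i$, with unit vectors $u_i$. The form $\xi$ disappears on differencing, and
\[ \Sigma'=\sum_{(x,y)\in\mc L'}V_1(x/L,y)\,e\big(\lambda_1L^2\Psi_1(x/L)\big). \]
Here $V_1$ satisfies the same conditions as $V$, and
\begin{gather}
\lambda_1=\lambda r_1r_2r_3,\qquad H^{-23}\le\lambda_1\le8H^{-16},\label{lamone}\\
\Psi_1(x)=\int_{[0,1]^3}(\partial_{u_1}\partial_{u_2}\partial_{u_3}\Psi)\Big(x+\frac1L\sum_is_ir_iu_i\Big)\,ds .\notag
\end{gather}

We claim that the Hessian matrix of $\Psi_1$ has norm $\gg1$ on $\frac13\le|x|\le3$. By \eqref{Hsmall} we have $r_i/L=o(1)$. So by compactness it is enough to show that the Hessian matrix of $\partial_{u_1}\partial_{u_2}\partial_{u_3}|x|$ is never zero. By rotation and homogeneity we may check this at $x=(1,0)$. The Taylor expansion of $\sqrt{(1+s)^2+t^2}$ has quintic part
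\[ Q=-\tfrac12s^3t^2+\tfrac38st^4, \]
whose third derivatives are
\[ Q_{sss}=-3t^2,\qquad Q_{sst}=-6st,\qquad Q_{stt}=-3s^2+\tfrac92t^2,\qquad Q_{ttt}=9st . \]
So the only homogeneous cubic operators with constant coefficients which annihilate $Q$ are the multiples of $\partial_t(3\partial_s^2+2\partial_t^2)$. This is not a product of three real linear factors, and the claim follows.

It remains to prove a second derivative test for $\Sigma'$. By a smooth partition of unity with $O(1)$ terms, we may assume that $x/L$ lies in a small disc on which $|\partial_u^2\Psi_1|\gg1$ for a single unit vector $u$. Rotate the coordinates $x=(x_1,x_2)$ so that $u=(1,0)$. A smooth partition of the variable $x_2$ into unit intervals then splits $\Sigma'$ into $O(L)$ sums of the form
\[ \Sigma''=\sum_{\mu\in\mc L'}V_2(\mu)\,e(\phi(\mu)),\qquad\phi(x,y)=\lambda_1L^2\Psi_1(x/L). \]
The function $V_2$ is supported in a tube parallel to the $x_1$-axis, of length $O(L)$ and bounded cross-section. Its derivatives are bounded, and $\partial_{x_1}V_2\ll1/L$. On the tube we have $|\partial^2_{x_1}\phi|\gg\lambda_1$, and all derivatives of $\phi$ of order at least two are $O(\lambda_1)=O(1)$. By Poisson summation,
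\[ \Sigma''\ll\sum_{\zeta\in\mc L^*}\Big|\int V_2(\mu)\,e\big(\phi(\mu)-\zeta\cdot\mu\big)\,d\mu\Big|, \]
where $\mc L^*$ is the dual lattice.

The image of the tube under $\nabla\phi$ lies within bounded distance of a curve of length $O(\lambda_1L)$. Hence for $R\ge1$ there are $O((1+\lambda_1L)R^{l+2})$ points $\zeta$ within distance $R$ of this image. If the distance of $\zeta$ is $R\ge1$, integration by parts bounds the integral by $O_j(LR^{-j})$ for every $j$. So the $\zeta$ with $R>L^\eps$ contribute $O(1)$. For the others we apply van der Corput's second derivative estimate to the integral over $x_1$, which gives $O(\lambda_1^{-1/2})$. Summing over the $O(L)$ tubes and renaming $\eps$, we get
\[ \Sigma'\ll L^{2+\eps}\big(\lambda_1^{1/2}+L^{-1}\lambda_1^{-1/2}\big)\ll L^{2+\eps}\big(H^{-8}+L^{-1}H^{23/2}\big) \]
by \eqref{lamone}. In view of \eqref{Hsmall}, this proves \eqref{goal}.
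\end{proof}

\begin{proof}[Proof of \thmref{thetathm}]
We split the sum in \eqref{window} by a smooth dyadic partition of unity in $|\mu_1|$. By \eqref{crude}, the part with $|\mu_1|\le2$ is $O(\Delta\log n)$, and the part with $|\mu_1|\ge L_0$ is negligible. There remain $O(\log n)$ pieces, each supported in $L/2\le|\mu_1|\le2L$ for some $2\le L\le2L_0$.

In such a piece we insert \eqref{stat}, whose error term contributes $O(1)$. We split $\Lambda^\circ$ into cosets of $2\Lambda$, on which $b$ is given by \lemref{gen}. We also write $e^{-\pi|\mu'|^2/2}$ as a sum, with summable coefficients, of smooth functions which are supported in unit balls and have uniformly bounded derivatives. After a translation in $\mu'$, the resulting sums are those of \lemref{vdc}, with $(x,y)=(\mu_1,\mu')$, $\mc L=2\Lambda$ and
\[ \lambda=\frac{\sqrt{\nu/\pi}}{L^4},\qquad\Psi(x)=\frac{|x|}{2\sqrt\pi}\,\psi\Big(\frac{L|x|}{\sqrt\nu}\Big). \]
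Since $L/\sqrt\nu=o(1)$, the function $\Psi$ tends to $|x|$ together with all its derivatives. The condition $\lambda\ge L^{-8/7}$ reads $L^{20/7}\le\sqrt{\nu/\pi}$. It holds for small $\eps$ and large $n$, because $\frac{20}7\cdot\frac{21}{122}=\frac{30}{61}<\frac12$. The piece is therefore
\begin{equation}\label{piece}
\ll\frac{\Delta}{(L\sqrt n)^{1/2}}\,L^{2+\eps}\Big(\frac{\sqrt n}{L^4}\Big)^{1/23}=\Delta\,L^\eps\Big(\frac{L}{n^{21/122}}\Big)^{61/46}\ll\Delta\,n^{2\eps}.
\end{equation}
Summing over the pieces completes the proof.
\end{proof}

\section{Proof of \thmref{mainthm}}
We shall write a CM form in terms of theta lifts whose finite components lie in a fixed finite-dimensional space and have controlled norm. We then recognize the values of these lifts as Taylor coefficients, and apply \thmref{thetathm}.

\begin{proof}
By \eqref{decomp} and \eqref{few}, it suffices to prove
\begin{equation}\label{adelic}
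\sup_{g\in G(\mf A)}|\phi(g)|\ll k^{\frac{10}{61}+\eps}\|\phi\|_2
\end{equation}
for a $U$-fixed vector $\phi$ of weight $k$ in a single CM representation $\pi$. Right translation by $\operatorname{diag}(1,-1)$ at $v_1$ preserves both norms, so we may equally treat weight $-k$. We may also fix $K$, the data of section~\ref{lifts}, and a set $S$ as in \thmref{cited} outside which $U$ is the standard maximal compact subgroup. In what follows, \emph{fixed} means independent of $k$, $\pi$ and $\phi$.

\subsection*{The real places}
After right multiplication by a fixed matrix, we may assume that $K^1_{v_1}=SO(2)$. Write
\[ W_{v_1}=M_2(\mf R)=\mf C\oplus\mf C\epsilon,\qquad\epsilon=\operatorname{diag}(1,-1), \]
where $\mf C$ is the span of $SO(2)$, so that $\epsilon w=\bar w\epsilon$. In the coordinates $w_1+w_2\epsilon$, the symplectic form is a non-zero real multiple of $\im(w_1\bar w_1'+w_2\bar w_2')$. Left multiplication by $e^{i\alpha}$ is the scalar $e^{i\alpha}$, and right multiplication by $e^{i\alpha}$ is $\operatorname{diag}(e^{i\alpha},e^{-i\alpha})$.

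Pass to the Fock model, after scaling and if necessary conjugating the coordinates. The monomial $w_1^aw_2^b$ has weight $\pm(a+b+1)$ for $SO(2)\subset G^1_{v_1}$, with a fixed sign. Each eigenspace of $K^1_{v_1}$ is spanned by the monomials with a given value of $a-b$. The form $Z_{v_1}$ is the inner product of the projections to one of these eigenspaces. By \thmref{cited}, that eigenspace embeds $SL(2,\mf R)$-equivariantly in $\pi$. Comparing extreme weights gives $|a-b|=k-1$. So, after possibly exchanging $w_1$ and $w_2$, it contains $e_{k-1}(w_1)$, a unit vector of weight $\pm k$.

At another real place $v$, the space $W_v$ is $\mf C^2$, with $K_v^1$ acting by scalars and $G_v^1$ as $SU(2)$. The eigenspaces of $K_v^1$ in the Fock model are the spaces of homogeneous polynomials, and these are irreducible under $SU(2)$. As $\pi_v$ is trivial, the one selected by $Z_v$ consists of the constants.

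We thus identify $W\otimes_{\mf Q}\mf R$ with $\mf C^{2d}$, and take
\[ \varphi_\infty=e_{k-1}(w_1),\qquad\text{so that}\quad\prod_{v\mid\infty}Z_v(\varphi_v,\varphi_v)=1 . \]

\subsection*{The finite places}
Let $\varphi^S$ be the standard vector at the finite places outside $S$. For $\varphi\in\bigotimes_{v\in S}\mc S_v$ put
\[ \iota(\varphi)=\theta(\varphi_\infty\otimes\varphi\otimes\varphi^S). \]
This is a vector in $\pi$ of weight $\pm k$ which is spherical outside $S$. We identify the space of such vectors with the irreducible representation $\pi_S$ of $G_S=\prod_{v\in S}G_v$. By \thmref{cited} the image of $\iota$ is non-zero. By \eqref{lift} it is stable under $G_S^+=G_S\cap G(\mf A)^+$, an open normal subgroup of finite index.

Since $\pi_S$ is admissible, there is an orthogonal projection $P$ onto this image, and it commutes with $G_S^+$. Let $g$ run over fixed representatives of $G_S/G_S^+$. By Schur's lemma, $\sum_g\pi(g)P\pi(g)^{-1}$ is a scalar $c_0$, and clearly $c_0\ge1$. Therefore
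\[ \phi=c_0^{-1}\sum_g\pi(g)\phi_g,\qquad\phi_g=P\pi(g)^{-1}\phi,\qquad\|\phi_g\|_2\le\|\phi\|_2 . \]
All the $\phi_g$ are invariant under a fixed compact open subgroup $\prod_{v\in S}U_v'$ of $\prod_{v\in S}G_v^1$. So in proving \eqref{adelic} we may assume that $\phi$ lies in the image of $\iota$ and is invariant under this subgroup.

Let $\mc H_v$ be the quotient of $\mc S_v$ by the radical of $Z_v$. By \thmref{cited}(b), the map $\iota$ identifies $\bigotimes_{v\in S}\mc H_v$ with its image, multiplying squared norms by $c\,L^S(1,\tilde\chi)$. We claim that each $\mc H_v^{U_v'}$ lifts linearly and isometrically into a fixed finite-dimensional subspace of $\mc S_v$.

Suppose first that $v$ is not split in $K$. Then $K_v^1$ is compact, and $\mc H_v$ is isometric to an eigenspace of $K_v^1$ in $\mc S_v$. The $U'_v$-invariants in this eigenspace have finite dimension, because $\pi_v$ is admissible as a representation of $G_v^1$. Only finitely many eigenspaces can arise, because the conductor of $\chi_v'$ is bounded. This proves the claim for such $v$.

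Suppose next that $v$ is split. Then $W_v$ is a sum of two Lagrangians which are stable under $G_v^1\times K_v^1=SL(2,F_v)\times F_v^\times$. In the corresponding model $\mc S_v=\mc S(F_v^2)$, the first factor acts linearly. The second acts by normalized dilations, twisted by a unitary character. For a suitable unitary character $\chi''$ we thus have
\[ Z_v(\varphi,\varphi)=\int_{F_v^2}\varphi^\natural(x)\overline{\varphi(x)}\,dx,\qquad\varphi^\natural(x)=\int_{F_v^\times}\varphi(tx)\,|t|\,\chi''(t)\,d^\times t . \]
Let $\mc P$ be the set of primitive integral vectors. Decomposing $F_v^2\setminus\{0\}$ into dilates of $\mc P$ gives $Z_v(\varphi,\varphi)=\int_{\mc P}|\varphi^\natural|^2$. The function $\varphi_0=\varphi^\natural\cdot1_{\mc P}$ satisfies $\varphi_0^\natural=\varphi^\natural$. Hence it has the same class in $\mc H_v$ as $\varphi$, and $\|\varphi_0\|^2=Z_v(\varphi,\varphi)$. If this class is $U_v'$-invariant, then $\varphi_0$ is invariant under the integral matrices in $U_v'$, and these have finitely many orbits on $\mc P$. The claim follows.

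Combining the claim with \eqref{Lone}, we obtain a fixed finite-dimensional space $\mc S_0\subset\mc S(\mf A_{\rm fin}^2)$ and a vector $\varphi_{\rm fin}\in\mc S_0$ such that
\begin{equation}\label{rep}
\phi=\theta(\varphi_\infty\otimes\varphi_{\rm fin}),\qquad\|\varphi_{\rm fin}\|\ll k^\eps\|\phi\|_2 .
\end{equation}

\subsection*{Values as Taylor coefficients}
The diagonally embedded group $Z_\infty^+$ acts trivially on $W$, and hence by scalars of modulus one in $\omega$. Since $A$ is a division algebra, $Z_\infty^+\mc G(F)\backslash\mc G(\mf A)$ is compact. Choose a compact set $\Omega_\infty\times\Omega_{\rm fin}$ which surjects onto it. The translates of $\mc S_0$ under $\Omega_{\rm fin}$ span a fixed finite-dimensional space $\mc S_1$. From \eqref{lift} and \eqref{rep} we get
\begin{equation}\label{supl}
\sup_{g\in G(\mf A)}|\phi(g)|\ll k^\eps\|\phi\|_2\ \sup_\ell|\ell(\varphi_\infty)|,
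\end{equation}
where $\ell$ runs over the functionals
\[ \ell(P)=\Theta\big(\omega(r)P\otimes\varphi'\big),\qquad r\in\Omega_\infty,\quad\varphi'\in\mc S_1,\quad\|\varphi'\|\le1, \]
on the smooth vectors of the Fock space.

There is a fixed lattice $\Lambda_0\subset W(F)$ whose image in the finite adelic Heisenberg group acts trivially on $\mc S_1$. Since $\Theta$ is invariant under the rational Heisenberg group, it follows that
\[ |\ell(\rho(\lambda)P)|=|\ell(P)|\qquad\text{for }\lambda\in\Lambda:=r^{-1}\Lambda_0 . \]
The lattices $\Lambda\subset\mf C^{2d}$ range over a compact set. Now define the entire function
\[ \vartheta(u)=\overline{\ell\big(e^{\pi\langle\,\cdot\,,u\rangle}\big)}\qquad(u\in\mf C^{2d}). \]
Then $|\vartheta(u)|e^{-\pi|u|^2/2}=|\ell(\rho(u)1)|$, which is $\Lambda$-periodic by \eqref{weylrel}. It is continuous in $(u,r,\varphi')$, so compactness gives $\|\vartheta\|\ll1$.

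Finally, $e^{\pi w_1\bar t}=\sum_n\overline{e_n(t)}\,e_n(w_1)$, with convergence in the space of smooth vectors. So the coefficients of $\vartheta$ in \eqref{taylor} are $a_n=\overline{\ell(e_n(w_1))}$. By \thmref{thetathm},
\[ |\ell(\varphi_\infty)|=|a_{k-1}|\ll k^{\frac{10}{61}+\eps}. \]
Inserting this in \eqref{supl} proves \eqref{adelic}, and with it \thmref{mainthm}.
\end{proof}

\begin{rmk}
\lemref{vdc} is needed only to go below the Weyl exponent. If the sums are estimated trivially, \eqref{piece} is replaced by $\Delta L^{3/2}n^{-1/4}$, and the choice $\Delta=n^{1/3}$ already gives $\|f\|_\infty\ll k^{1/6+\eps}$. In the other direction, square-root cancellation in these sums for all $L\le\sqrt n$ would allow $\Delta$ to be an arbitrarily small power of $n$. This would give the bound $k^\eps$ suggested in \cite{ds} for CM forms.
\end{rmk}

\end{document}
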